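\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\usepackage[top=25mm, bottom=30mm, left=23mm, right=23mm]{geometry}

\newtheorem{Thm}{\bf Theorem}[section]
\newtheorem{Lem}[Thm]{\bf Lemma}
\newtheorem{Pro}[Thm]{\bf Proposition}
\newtheorem{ThmA}{\bf Theorem}
\renewcommand{\theThmA}{\Alph{ThmA}}
\newtheorem{CorA}[ThmA]{\bf Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bits}{\mathbf{F}_2}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Tr}{\operatorname{Tr}}
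\newcommand{\md}{\operatorname{mod}}
\newcommand{\Erg}{\operatorname{Erg}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}

\title{\bf Modular flows on group factors and the complexity of W$^*$-equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two countable groups are W$^*$-equivalent if their von Neumann algebras are isomorphic. Sasyk and T\"ornquist raised the question of how complex this relation is. We assign to each ergodic measure preserving transformation $T$, in a Borel way, a countable ICC group $\Gamma_T$ such that $L\Gamma_T\simeq L\Gamma_{T'}$ holds exactly when $T$ and $T'$ are conjugate. It follows that W$^*$-equivalence cannot be classified by countable structures, and in particular that it is not Borel reducible to isomorphism of groups. Although $L\Gamma_T$ is of type II$_1$, it carries a modular flow which every isomorphism preserves up to a cocycle. We recover $T$ from the center of the corresponding core.
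\end{abstract}

\section{Introduction}

A countable group $\Gamma$ generates a von Neumann algebra $L\Gamma$, which is a II$_1$ factor when $\Gamma$ is infinite and ICC. Two groups are called \textit{W$^*$-equivalent} if their algebras are isomorphic. The two extreme behaviors of this relation are well documented. By Connes' theorem \cite{Co76}, the infinite amenable ICC groups form a single class. At the other end, Popa's deformation/rigidity theory has produced large families of groups on which W$^*$-equivalence is just isomorphism \cite{Po04,IPV10,CIOS21}.

Descriptive set theory measures the difficulty of the relation as a whole. Given equivalence relations $E$ and $F$ on standard Borel spaces, $E$ is \textit{Borel reducible} to $F$ if there is a Borel map $f$ such that $xEy$ is equivalent to $f(x)Ff(y)$. One says that $E$ is \textit{classifiable by countable structures} if it is Borel reducible to the isomorphism relation of some class of countable structures, such as graphs, ordered groups or rings. Sasyk and T\"ornquist proved that neither II$_1$ factors \cite{ST09a} nor Araki--Woods factors \cite{ST10} admit such a classification. Their examples depend on continuous parameters, namely actions and states. A group factor is specified by a countable structure, and they point out in \cite{ST09b} that the complexity of W$^*$-equivalence is unknown.

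Rigidity theorems give lower bounds for this complexity by recovering a group from its factor. Such bounds cannot go beyond countable structures, and to our knowledge no bound beyond them was available. Our main theorem provides one. We write $\Erg$ for the Polish space of ergodic Lebesgue measure preserving transformations of $[0,1]$, and we regard countable groups as points of the Polish space of group structures on $\N$.

\begin{ThmA}\label{thmA}
There is a Borel map $T\mapsto\Gamma_T$ from $\Erg$ to the countable groups such that each $\Gamma_T$ is ICC and locally virtually free, and such that for $T,T'\in\Erg$ the following conditions are equivalent.
\begin{itemize}
\item[$\rm(1)$] The transformations $T$ and $T'$ are conjugate.
\item[$\rm(2)$] The factors $L\Gamma_T$ and $L\Gamma_{T'}$ are isomorphic.
\item[$\rm(3)$] The factors $L\Gamma_T$ and $L\Gamma_{T'}$ are stably isomorphic.
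\end{itemize}
\end{ThmA}

Conjugacy on $\Erg$ is not classifiable by countable structures \cite{Hj01,FW04}, and it is a complete analytic set \cite{FRW11}. We therefore obtain the following corollary.

\begin{CorA}\label{corB}
W$^*$-equivalence of countable groups is not classifiable by countable structures. In particular, there is no Borel assignment $\Gamma\mapsto\Gamma^*$ of countable groups such that $L\Gamma\simeq L\Lambda$ is equivalent to $\Gamma^*\simeq\Lambda^*$. This remains true for ICC locally virtually free groups, on which W$^*$-equivalence is moreover complete analytic.
\end{CorA}

We do not determine the exact place of W$^*$-equivalence in the Borel reducibility hierarchy. Our groups are not finitely generated, and we do not know whether Corollary \ref{corB} holds for finitely generated groups.

\subsection*{Modular flows on II$_1$ factors}

The formulation of Theorem \ref{thmC} below follows Isono's work on type III inclusions \cite{Is19}, which builds on \cite{HSV16}. He showed that a Popa intertwiner can be made to intertwine modular flows as well, so that subalgebras can be compared in continuous cores. He then used the modular flow as a canonical extra symmetry, which turns a cocycle conjugacy of actions into a conjugacy. Both steps have analogues inside a II$_1$ factor. The theorems of \cite{Is19} do not apply directly, since the flow we need is not the modular flow of a state on the factor.

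The flow comes from an observation of Meesschaert and Vaes \cite{MV13}. An abelian subalgebra $D$ of a II$_1$ factor $M$, if it is not maximal abelian, can be moved by partial isometries of $M$ in a way that does not preserve the trace on $D$. When such partial isometries generate $M$, we call $D$ \textit{discrete}. Their Radon--Nikodym derivatives then define a flow $\gamma^D$ on $M$, and we call $C_D(M):=M\rtimes_{\gamma^D}\R$ the \textit{core}. See Section \ref{sec:modular} for the definitions, and \cite{ILP96} for the modular theory of discrete inclusions in general.

\begin{ThmA}\label{thmC}
Let $M$ be a $\rm II_1$ factor, and let $Q_1,Q_2\subset M$ be quasi-regular von Neumann subalgebras whose centers $D_1,D_2$ are discrete. Assume that $Q_1\preceq_MQ_2$ and $Q_2\preceq_MQ_1$. Then there exist a partial isomorphism $\varphi$ from the spectrum of $D_2$ to that of $D_1$, a nonzero $\varphi$-intertwiner $v\in M$, and a $\gamma^{D_2}$-cocycle $(w_t)_{t\in\R}$ such that
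$$\gamma_t^{D_1}=\Ad(w_t)\circ\gamma^{D_2}_t\quad\text{and}\quad w_t\gamma_t^{D_2}(v)=v\,\omega_\varphi^{it}\quad\text{for all }t\in\R,$$
where $\omega_\varphi$ is the Radon--Nikodym derivative of $\varphi$. In particular, the dual actions on the centers of $C_{D_1}(M)$ and $C_{D_2}(M)$ are conjugate.
\end{ThmA}

This is a counterpart of the main theorem of \cite{Is19}. It is close in content to \cite[Theorem 3.3]{MV13}, which was used there to show that the factor of the Baumslag--Solitar group $\mathrm{BS}(n,m)$ remembers the number $|n/m|$. The new points of the present article are that this invariant is \textit{complete} on a large class of group factors, and that it can encode an arbitrary ergodic transformation.

\subsection*{Application: group factors classified by a flow}

Let $\bits$ be the field with two elements. Put $Z:=\bigoplus_{i\geq1}\bits$ and $Z_j:=\bigoplus_{i\geq j}\bits\subset Z$. Let $X:=\prod_{i\geq1}\bits$ be the dual of $Z$, with its Haar measure $\mu$. We call a sequence $\cU=(U_n)_{n\geq1}$ of nonzero finite subgroups of $Z$ \textit{admissible} if the set
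$$N_j:=\{n\mid U_n\subset Z_j\}$$
is cofinite for every $j$. Repetitions are allowed. Put $a_n(x):=1$ if $x\in X$ vanishes on $U_n$, and $a_n(x):=0$ otherwise. If $x,x'\in X$ are \textit{tail equivalent}, meaning that they differ in finitely many coordinates, then
$$c(x',x):=\sum_n\big(a_n(x')-a_n(x)\big)$$
is a finite sum. We denote by $W_\cU$ the translation action of $\R$ on the algebra of all $F\in L^\infty(X\times\R)$ such that
\begin{equation}\label{eq:W}
F(x',\,s-c(x',x)\log4)=F(x,s)\quad\text{whenever $x$ and $x'$ are tail equivalent.}
\end{equation}
In Section \ref{sec:groups} we associate a countable group $\Gamma_\cU$ with every admissible sequence $\cU$.

\begin{ThmA}\label{thmD}
For every admissible $\cU$, the group $\Gamma_\cU$ is ICC and locally virtually free, and $L\Gamma_\cU$ has fundamental group $\R_+^*$. If $\cU$ and $\cU'$ are admissible and neither $W_\cU$ nor $W_{\cU'}$ is conjugate to the translation action on $L^\infty(\R)$, then $L\Gamma_\cU\simeq L\Gamma_{\cU'}$ holds if and only if $W_\cU$ and $W_{\cU'}$ are conjugate.
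\end{ThmA}

\subsection*{Idea of the proof of Theorem \ref{thmA}}

We hide $T$ in a Plancherel measure. The minimal central projections in the algebra of a finite group have traces proportional to the squares of the dimensions of the irreducible representations. For this reason, an infinite locally finite commensurated subgroup $K\leq\Gamma$ can produce a type III equivalence relation on the spectrum of the center of $LK$.

Each $U_n$ gives a small $2$-group which works as a switch: it changes the Plancherel weights by a factor $4$ when a linear condition on $x$ holds. Two distinct lines over $\bits$ meet only at the origin, so these switches can simulate any nonnegative integer valued function of finitely many bits, away from the origin. This lets us prescribe the Radon--Nikodym cocycle up to a coboundary, and we choose it so that $W_\cU$ is a suspension of $T$.

Finally we adjoin infinitely many free stable letters. They make the position of $LK$ rigid, and they also make the factor independent of all choices in the coding. The orbits of $T$ alone would carry no information, by Dye's theorem. It is the modular flow that retains $T$ itself.

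\tableofcontents

\section{Preliminaries}

All von Neumann algebras have separable predual. A \textit{tracial} algebra comes with a faithful normal finite trace $\tau$, which need not be a state. Null sets are neglected, $\F_\infty$ is the free group of countably infinite rank, and $\cH^\infty:=\cH\otimes\ell^2$ for a bimodule $\cH$. We use the following fact twice: if almost every fiber of a measurable field of factors is isomorphic to one fixed factor, then the isomorphisms can be chosen measurably \cite[Section IV.8]{Ta79}.

\subsection*{Popa's intertwining theory}

For subalgebras $Q_1,Q_2$ of a tracial algebra $M$, we write $Q_1\preceq_MQ_2$ if $L^2(M)$ contains a nonzero $Q_1$-$Q_2$-subbimodule which is finitely generated as a right Hilbert $Q_2$-module \cite{Po03}. An element $a\in M$ \textit{quasi-normalizes} a subalgebra $Q$ if there are finitely many $b_i\in M$ with $Qa\subset\sum_ib_iQ$ and $aQ\subset\sum_iQb_i$. We say that $Q$ is \textit{quasi-regular} if these elements generate $M$. For example, $LK\subset L\Gamma$ is quasi-regular if $K$ is a commensurated subgroup of $\Gamma$.

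\subsection*{Circular extensions}

Let $(Q,\tau)$ be tracial and let $\cH$ be a $Q$-bimodule. We denote by $Q\{\cH\}$, or by $(Q,\tau)\{\cH\}$, Shlyakhtenko's algebra associated with the symmetric bimodule $\cH\oplus\overline{\cH}$; see \cite{Sh99} and \cite[Section 3]{KV16}. It is a tracial algebra, generated on the full Fock space by $Q$ and the circular elements $\ell(\xi)+\ell(\overline\xi)^*$, where $\xi\in\cH$ is left and right bounded. It depends only on $(Q,\tau)$ and the isomorphism class of $\cH$, and it does not change when $\tau$ is multiplied by a scalar. The following properties are standard \cite{Sh98,Sh99}.
\begin{itemize}\item[(C1)] The algebra $Q\{\bigoplus_i\cH_i\}$ is the free product of the $Q\{\cH_i\}$ amalgamated over $Q$, and $Q\{L^2(Q)^\infty\}=Q\ovt L\F_\infty$.
\item[(C2)] If $Q\subset P$ is a trace preserving inclusion, then $P*_QQ\{\cH\}=P\{L^2(P)\otimes_Q\cH\otimes_QL^2(P)\}$.
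\item[(C3)] If $q\in Q$ is a projection with central support $1$, then $qQ\{\cH\}q=(qQq)\{q\cH q\}$.
\end{itemize}
Indeed, an operator valued circular family is determined by its covariance. In (C2), both sides are generated by $P$ and a circular family whose covariance is the original one composed with $E_Q$. In (C3), choose partial isometries $v_i\in Q$ with $v_i^*v_i\leq q$ and $\sum_iv_iv_i^*=1$. The corner is then generated by $qQq$ and the circular elements of the vectors $v_i^*\xi v_k$.

We need the following case of a theorem of Krogager and Vaes.

\begin{Thm}[{\cite[Theorem 4.1]{KV16}}]\label{thm:KV}
Let $Q$ be an amenable tracial algebra and put $M:=Q\{\cH\}$. If $B\subset M$ is an amenable von Neumann subalgebra whose normalizer generates a non-amenable algebra, then $B\preceq_MQ$.
\end{Thm}

In general $Q\{\cH\}$ depends on the trace of $Q$. The next lemma removes this dependence when the multiplicity is infinite. Its proof is a compression argument in the style of \cite{Sh98}.

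\begin{Lem}\label{lem:trace}
Let $(Q,\tau)$ be tracial, and let $\cK$ be a $Q$-bimodule such that $\cK\simeq\cK^\infty$ and $L^2(Q)\subset\cK$. Assume that $M:=(Q,\tau)\{\cK\}$ is a factor.
\begin{itemize}
\item[$\rm(1)$] Every nonzero corner of $M$ is isomorphic to $M$.
\item[$\rm(2)$] If $\tau'$ is another faithful normal finite trace on $Q$ and $(Q,\tau')\{\cK\}$ is a factor, then this factor is isomorphic to $M$.
\end{itemize}
\end{Lem}
\begin{proof}
Put $D:=\cZ(Q)$. Take $h\in D$ with $0\leq h\leq1$ and support $1$, and put $\tau_h:=\tau(h\,\cdot\,)$. We show that $(Q,\tau_h)\{\cK\}\simeq pMp$ for a projection $p$ with $\tau(p)=\tau(h)$.

Since $\cK\simeq L^2(Q)^\infty\oplus\cK$, properties (C1) and (C2) give
$$M=P\{L^2(P)\otimes_Q\cK\otimes_QL^2(P)\},\quad\text{where }P:=Q\ovt L\F_\infty.$$
Put $P_0:=D\ovt L\F_\infty$ and take a projection $p\in P_0$ with $E_D(p)=h$. Every fiber of $pP_0p$ over $D$ is isomorphic to $L\F_\infty$ by \cite{Ra92}, so there is a $D$-linear isomorphism $pP_0p\simeq P_0$. The algebra $P$ is the fiberwise tensor product of $Q$ and $P_0$ over $D$. We thus get a trace preserving isomorphism
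$$pPp\simeq(Q,\tau_h)\ovt L\F_\infty$$
which sends $ap$ to $a$ for $a\in Q$. The projections $p\otimes1$ and $1\otimes1$ are equivalent in $P_0\ovt\B(\ell^2)$, which commutes with $Q$. Hence $(pL^2(P))^\infty\simeq L^2(pPp)^\infty$ as $pPp$-$Q$-bimodules, and similarly on the other side. Using (C3), then $\cK\simeq\cK^\infty$, and then (C1) and (C2) again, we obtain
$$pMp=(pPp)\{L^2(pPp)\otimes_Q\cK\otimes_QL^2(pPp)\}\simeq(Q,\tau_h)\{\cK\}.$$

Constant functions $h$ give item (1). For item (2), write $\tau'=\tau_k$ and take $h:=\min(1,k)$. Then $(Q,\tau_h)\{\cK\}$ is isomorphic to a corner of each of the two factors, and item (1) applies to both.
\end{proof}

\subsection*{Nonsingular equivalence relations}

Let $\cR$ be a countable nonsingular equivalence relation on $(\Xi,m)$. Its Radon--Nikodym cocycle $\omega$ is defined by $\omega(\varphi(\xi),\xi)=\frac{d(m\circ\varphi)}{dm}(\xi)$ for partial isomorphisms $\varphi$ with graph in $\cR$. The \textit{associated flow} is the translation action of $\R$ on the algebra of all $F\in L^\infty(\Xi\times\R)$ such that $F(\eta,s+\log\omega(\eta,\xi))=F(\xi,s)$ for $(\eta,\xi)\in\cR$. An ergodic relation is of type III when this flow is not conjugate to the translation action on $L^\infty(\R)$.

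\begin{Thm}[{\cite{Kr76}}]\label{thm:Krieger}
Two ergodic hyperfinite equivalence relations of type $\rm III$ with conjugate associated flows are isomorphic, by a measure class preserving isomorphism.
\end{Thm}

Let $(\cN,\Tr)$ be the hyperfinite II$_\infty$ factor, and define $\md(\theta)>0$ for $\theta\in\Aut(\cN)$ by $\Tr\circ\,\theta=\md(\theta)\Tr$. The factor $\cN$ admits a trace scaling flow, and the kernel of $\md$ is the closure of the inner automorphisms \cite{Co75}. The cohomology lemma of Bures, Connes, Krieger and Sutherland, applied to the inner automorphisms as a normal Borel subgroup of the Polish group $\Aut(\cN)$, therefore reads as follows.

\begin{Thm}[{\cite{JT84}, \cite[Theorem XIII.3.26]{Ta03}}]\label{thm:cohomology}
Let $\cR$ be an ergodic hyperfinite equivalence relation on $(\Xi,m)$, and let $\beta,\beta'\colon\cR\to\Aut(\cN)$ be measurable cocycles with $\md\beta=\md\beta'$. Then there are measurable maps $\theta\colon\Xi\to\Aut(\cN)$ and $u$ from $\cR$ to the unitary group of $\cN$ such that
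$$\beta'(\eta,\xi)=\Ad(u(\eta,\xi))\circ\theta(\eta)\circ\beta(\eta,\xi)\circ\theta(\xi)^{-1}\quad\text{for almost all }(\eta,\xi)\in\cR.$$
\end{Thm}

\section{Intertwining theory with modular flows}\label{sec:modular}

In this section we construct the flow $\gamma^D$ and prove Theorem \ref{thmC}.

\subsection*{The flow of a discrete abelian subalgebra}

Let $M$ be tracial, and let $D_i=L^\infty(X_i,m_i)$ for $i=1,2$ be unital abelian subalgebras, where $m_i$ is given by the trace. Let $\varphi\colon B\to A$ be a nonsingular isomorphism between subsets $B\subset X_2$ and $A\subset X_1$, and put $\omega_\varphi:=d(m_1\circ\varphi)/dm_2$ on $B$. We call $v\in M$ a \textit{$\varphi$-intertwiner} if
$$v=v1_B\quad\text{and}\quad dv=v\,(d\circ\varphi)\quad\text{for all }d\in D_1.$$

Suppose that $D_1=D_2=D$. The product of a $\varphi$-intertwiner and a $\psi$-intertwiner is a $\varphi\circ\psi$-intertwiner, and the adjoint of a $\varphi$-intertwiner is a $\varphi^{-1}$-intertwiner. So the intertwiners span a $*$-algebra, which contains $D'\cap M$. We say that $D$ is \textit{discrete} if this $*$-algebra is weakly dense in $M$.

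\begin{Lem}\label{lem:flow}
If $D\subset M$ is discrete, there is a unique continuous trace preserving action $\gamma^D$ of $\R$ on $M$ such that $\gamma_t^D(v)=v\,\omega_\varphi^{it}$ for every $\varphi$-intertwiner $v$. It is trivial on $D'\cap M$.
\end{Lem}
\begin{proof}
Let $v$ be a $\varphi$-intertwiner and $w$ a $\psi$-intertwiner. For $d\in D$ we have
$$w^*v\,(d\circ\varphi)=w^*dv=(d\circ\psi)\,w^*v.$$
Applying $E_D$, we see that $E_D(w^*v)$ is supported on the set where $\varphi$ and $\psi$ are both defined and equal. On this set $\omega_\varphi=\omega_\psi$. Hence $\tau(\omega_\psi^{-it}w^*v\,\omega_\varphi^{it})=\tau(w^*v)$. It follows that the formula defines a $\|\cdot\|_2$-isometric linear map on the span of the intertwiners. This map fixes $1$, and the chain rule $\omega_{\varphi\circ\psi}=(\omega_\varphi\circ\psi)\,\omega_\psi$ shows that it preserves products and adjoints. We get a $\|\cdot\|_2$-continuous one-parameter group of trace preserving automorphisms of a dense $*$-subalgebra, and it extends to $M$. Elements of $D'\cap M$ are intertwiners for the identity map, so they are fixed.
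\end{proof}

\subsection*{Proof of Theorem \ref{thmC}}

We first pass from an intertwining of subalgebras to an intertwining of their centers.

\begin{Lem}\label{lem:centers}
Let $M$ be a $\rm II_1$ factor, and let $Q_1,Q_2\subset M$ be quasi-regular with $Q_1\preceq_MQ_2$ and $Q_2\preceq_MQ_1$. Then there is a nonzero $\varphi$-intertwiner between $D_1:=\cZ(Q_1)$ and $D_2:=\cZ(Q_2)$ for some $\varphi$.
\end{Lem}
\begin{proof}
Consider the closed span of all $Q_1$-$Q_2$-subbimodules of $L^2(M)$ which are finitely generated on the right. It is nonzero, and it is invariant under left multiplication by quasi-normalizers of $Q_1$ and right multiplication by quasi-normalizers of $Q_2$. Since $M$ is a factor, it is all of $L^2(M)$. As $Q_2\preceq_MQ_1$, there is also a nonzero $Q_1$-$Q_2$-subbimodule $\cH'$ which is finitely generated on the left. Project onto $\cH'$ a subbimodule of the first kind which is not orthogonal to $\cH'$, and take the closure. We obtain a nonzero subbimodule $\cH$ which is finitely generated on both sides.

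Let $\mathcal A\subset\B(\cH)$ be the abelian von Neumann algebra generated by the left action of $D_1$ and the right action of $D_2$. Let $N$ be the commutant of the right action of $Q_2$, and let $\pi\colon Q_1\to N$ be the left action. We have $\cH\simeq p(\mathbb C^n\otimes L^2(Q_2))$ and $N\simeq p(\M_n\otimes Q_2)p$ for some $n$ and $p$. Thus $N$ is finite, and $L^2(N)$ embeds in $\cH^{\oplus n}$ as a left $N$-module. In particular, $L^2(N)$ is finitely generated as a left $Q_1$-module.

Fix a faithful trace on $N$. Since $\mathcal A\subset\pi(Q_1)'\cap N$, the expectation onto $\pi(Q_1)$ maps $\mathcal A$ into $\pi(D_1)$. Hence $L^2(N)$ contains the left $Q_1$-module $L^2(\pi(Q_1))\otimes_{\pi(D_1)}L^2(\mathcal A)$. Comparing center valued dimensions, we find that $L^2(\mathcal A)$ has bounded multiplicity over $\pi(D_1)$. So the map from the spectrum of $\mathcal A$ to $X_1$ is finite-to-one. By symmetry, so is the map to $X_2$. There is then a nonzero projection $z\in\mathcal A$ on which both maps are injective, that is, both $D_1$ and $D_2$ map onto $\mathcal Az$.

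This gives a partial isomorphism $\varphi\colon B\to A$ such that $\zeta=\zeta1_B$ and $d\zeta=\zeta(d\circ\varphi)$ for all $\zeta\in z\cH$ and $d\in D_1$. The partial isometry in the polar decomposition of any nonzero $\zeta\in z\cH$ is a $\varphi$-intertwiner.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Take $v$ and $\varphi$ from Lemma \ref{lem:centers}. We use Connes' $2\times2$ matrix trick \cite{Co73}. Consider $D:=D_1\oplus D_2$ on the diagonal of $M\otimes\M_2$. The von Neumann algebra generated by the intertwiners of $D$ contains $M\oplus M$ and $v\otimes e_{12}$. Since $M$ is a factor, it is $M\otimes\M_2$. So $D$ is discrete.

The flow $\gamma^D$ fixes $1\otimes e_{11}$ and $1\otimes e_{22}$, and it restricts to $\gamma^{D_1}$ and $\gamma^{D_2}$ on the two corners. Define unitaries $w_t\in M$ by $\gamma^D_t(1\otimes e_{12})=w_t\otimes e_{12}$. Then $\gamma_t^{D_1}=\Ad(w_t)\circ\gamma_t^{D_2}$ and $w_{s+t}=w_s\gamma_s^{D_2}(w_t)$. Applying $\gamma^D_t$ to $v\otimes e_{12}=(1\otimes e_{12})(v\otimes e_{22})$ gives $v\,\omega_\varphi^{it}=w_t\gamma_t^{D_2}(v)$.

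Finally, the map which is the identity on $M$ and sends $\lambda_t$ to $w_t\lambda_t$ is an isomorphism $C_{D_1}(M)\to C_{D_2}(M)$, and it commutes with the dual actions.
\end{proof}

\section{The groups $\Gamma_\cU$ and their cores}\label{sec:groups}

Throughout this section we fix an admissible sequence $\cU=(U_n)_n$.

\subsection*{Construction of the groups}

For each $n$, let $U_n'$ be a copy of $U_n$, and write $u'\in U'_n$ for the copy of $u\in U_n$. Let $e_n$ be the automorphism of $Z\oplus\bigoplus_kU'_k$ which fixes $Z$ and each $U_k'$ with $k\neq n$, and which sends $u'\in U_n'$ to $u'+u$. The $e_n$ are commuting involutions. We put
$$K_j:=\Big(Z_j\oplus\bigoplus_{n\in N_j}U_n'\Big)\rtimes\bigoplus_{n\in N_j}\langle e_n\rangle\quad\text{and}\quad K:=K_1.$$
The group $K$ is locally finite, $Z$ is central in $K$, and each $K_j$ has finite index in $K$. We define the multiple HNN extension
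$$\Gamma_\cU:=\big\langle K,\ f_{j,k}\ (j,k\geq1)\ \big|\ f_{j,k}\text{ commutes with }K_j\big\rangle.$$
The subgroup $K$ is commensurated. By Britton's lemma, a finite subgroup $K^0\leq K$ and finitely many letters $f_{j,k}$ generate a multiple HNN extension of $K^0$, which is virtually free. So $\Gamma_\cU$ is locally virtually free.

Put $M:=L\Gamma_\cU$, $Q_j:=LK_j$, $Q:=LK$ and $D:=\cZ(Q)$. The algebra $M$ is the free product over $Q$ of the algebras $Q*_{Q_j}(Q_j\ovt L\F_\infty)$. By (C1) and (C2),
\begin{equation}\label{eq:model}
M=Q\{\cK\},\quad\text{where }\cK:=\bigoplus_{j\geq1}\big(L^2(Q)\otimes_{Q_j}L^2(Q)\big)^\infty.
\end{equation}
We have $\cK\simeq\cK^\infty$, and the summand $j=1$ shows that $L^2(Q)\subset\cK$.

\begin{Lem}\label{lem:commutant}
Let $\F\simeq\F_\infty$ be the subgroup generated by $(f_{1,k})_k$. Then $L\F$ commutes with $Q$, and $(Q\vee L\F)'\cap M=D$.
\end{Lem}
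\begin{proof}
The group $\Gamma_\cU$ is an amalgam over $K$ in which one of the two vertex groups is $K\times\F$. If $g\notin K\times\F$, then the intersection of $K\times\F$ with its conjugate by $g$ lies in a conjugate of the torsion group $K$. So no nontrivial element of $\F$ commutes with $g$. Since $\F$ is ICC, every element of $\Gamma_\cU\setminus K$ has infinitely many $\F$-conjugates. Hence $(L\F)'\cap M=Q$, and the lemma follows.
\end{proof}

\subsection*{The Plancherel relation}

We decompose $Q$ over its central subalgebra $LZ=L^\infty(X,\mu)$. The fiber at $x$ is the tracial infinite tensor product $\bigotimes_nE_n(x)$. Here $E_n(x)=C(\widehat{U_n})\rtimes\Z/2\Z$, where the generator translates $\widehat{U_n}$ by $x|_{U_n}$. If $a_n(x)=1$, this algebra is abelian of dimension $2|U_n|$. If $a_n(x)=0$, it is a sum of $|U_n|/2$ copies of $\M_2$. We fix identifications, depending only on $x|_{U_n}$,
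$$E_n(x)=\B(H_n(x))\otimes C(\Omega_n(x)),\qquad\dim H_n(x)=2^{1-a_n(x)},\qquad|\Omega_n(x)|=4^{a_n(x)}\,|U_n|/2.$$
In both cases the trace induces the uniform measure on $\Omega_n(x)$.

We have $\mu(a_n=0)\geq1/2$, and by admissibility infinitely many of the $a_n$ depend on pairwise disjoint sets of coordinates. So for almost every $x$, we have $a_n(x)=0$ for infinitely many $n$. Put
$$\Xi:=\{\xi=(x,w)\mid x\in X,\ w\in\textstyle\prod_n\Omega_n(x)\},$$
with the measure $m$ under which $x$ has law $\mu$ and the $w_n$ are conditionally independent and uniform. Then
$$D=L^\infty(\Xi,m)\quad\text{and}\quad Q=\int_\Xi^\oplus Q_\xi\,dm(\xi),\quad\text{where }Q_\xi=\bigotimes_n\B(H_n(x))$$
is the hyperfinite II$_1$ factor. The subalgebra $Q_j$ consists of the fields $x\mapsto y(x)\in\bigotimes_{n\in N_j}E_n(x)$ which depend only on $(x_i)_{i\geq j}$.

Define an equivalence relation $\cR_j$ on $\Xi$ by
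$$(x,w)\sim(x',w')\quad\Longleftrightarrow\quad x_i=x_i'\text{ for all }i\geq j,\ \text{ and }\ w_n=w_n'\text{ for all }n\in N_j.$$
Its classes $[\xi]_j$ are finite, and $\cZ(Q_j)$ is the algebra of $\cR_j$-invariant functions. The union $\cR:=\bigcup_j\cR_j$ is hyperfinite. The conditional probability of $\xi=(x,w)$ in $[\xi]_j$ equals
\begin{equation}\label{eq:cond}
2^{-(j-1)}\prod_{n\notin N_j}|\Omega_n(x)|^{-1}.
\end{equation}
The Radon--Nikodym cocycle of $\cR$ is therefore
\begin{equation}\label{eq:RN}
\omega\big((x',w'),(x,w)\big)=4^{-c(x',x)}.
\end{equation}
A change of finitely many $w_n$ has $\omega=1$, and by the zero-one law a function invariant under all such changes does not depend on $w$. It follows from \eqref{eq:W} and \eqref{eq:RN} that the associated flow of $\cR$ is $W_\cU$. The same argument, followed by the zero-one law on $X$, shows that $\cR$ is ergodic.

\begin{Pro}\label{pro:core}
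The algebra $M$ is a $\rm II_1$ factor, $D\subset M$ is discrete, and the dual action on the center of $C_D(M)$ is conjugate to $W_\cU$.
\end{Pro}
\begin{proof}
Fix a letter $f=f_{j,k}$, and let $u_f\in M$ be its unitary. Partition $\Xi$ into finitely many pieces according to the values of $x_1,\dots,x_{j-1}$ and of $(x|_{U_n},w_n)$ for $n\notin N_j$. Each piece meets each $\cR_j$-class at most once. So for two pieces $A$ and $B$, the set $\cR_j\cap(A\times B)$ is the graph of a partial isomorphism $\varphi$. These graphs cover $\cR_j$.

Put $v:=1_Au_f1_B$. For $d\in D$, let $d_0\in\cZ(Q_j)$ be the function which agrees with $d$ on $A$ and vanishes outside the $\cR_j$-saturation of $A$. Since $u_f$ commutes with $Q_j$, we get $dv=vd_0=v(d\circ\varphi)$. Thus $v$ is a $\varphi$-intertwiner. By Britton's lemma, $E_Q(u_f^*yu_f)=E_{Q_j}(y)$ for $y\in Q$. Hence
\begin{equation}\label{eq:support}
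E_D(v^*v)=1_B\,E_{Q_j}(1_A)\quad\text{is strictly positive on the domain of }\varphi.
\end{equation}
The elements $v$ and the algebra $Q\subset D'\cap M$ generate $M$, so $D$ is discrete. By Lemma \ref{lem:commutant}, a central element of $M$ lies in $D$, and by \eqref{eq:support} it is $\cR$-invariant. So $M$ is a factor.

We turn to the core. It is the fixed point algebra of $\gamma^D_t\otimes\Ad(\rho_t)$ in $M\ovt\B(L^2(\R))$, where $\rho$ is the right regular representation. The flow $\gamma^D$ is trivial on $Q\vee L\F$. Lemma \ref{lem:commutant} therefore gives
$$\cZ(C_D(M))\subset\big(D\ovt\B(L^2(\R))\big)\cap C_D(M)=D\ovt L\R.$$
Identify the last algebra with $L^\infty(\Xi\times\R)$, so that $\lambda_t$ is the function $e^{its}$ and the dual action translates $s$. This algebra commutes with $Q$ and with $L\R$. For $v$ and $\varphi$ as above, we have $d\lambda_tv=v\,(d\circ\varphi)\,\omega_\varphi^{it}\lambda_t$. By normality,
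$$Fv=v\,(F\circ\widetilde\varphi)\quad\text{for all }F\in L^\infty(\Xi\times\R),\qquad\text{where }\widetilde\varphi(\xi,s):=(\varphi(\xi),s+\log\omega_\varphi(\xi)).$$
By \eqref{eq:support}, $F$ commutes with $v$ if and only if $F\circ\widetilde\varphi=F$ on the domain of $\widetilde\varphi$. So the center of $C_D(M)$, with the dual action, is the associated flow of $\cR$.
\end{proof}

\section{Classification of the factors $L\Gamma_\cU$}

In this section we prove Theorem \ref{thmD}. We keep the notation of Section \ref{sec:groups}.

\subsection*{A normal form for the bimodule}

Put $\cQ:=L^\infty(\Xi)\ovt\cN$. For a measurable cocycle $\beta\colon\cR\to\Aut(\cN)$, let $\cK_\beta$ be the Hilbert space $L^2(\cR)\otimes L^2(\cN)$ with the $\cQ$-bimodule structure
$$(a\cdot\zeta\cdot b)(\eta,\xi):=a(\eta)\,\zeta(\eta,\xi)\,\beta(\eta,\xi)(b(\xi)).$$
Up to isomorphism, it depends on $m$ only through its measure class.

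\begin{Lem}\label{lem:normal}
There are a measurable cocycle $\beta\colon\cR\to\Aut(\cN)$, with $\md\beta$ cohomologous to $\omega^{-1/2}$, and a projection $p\in\cQ$ with central support $1$, such that the pair $(Q,\cK)$ is isomorphic to $(p\cQ p,(p\cK_\beta p)^\infty)$.
\end{Lem}
\begin{proof}
For $\xi=(x,w)\in\Xi$, put
$$H^j_\xi:=\bigotimes_{n\notin N_j}H_n(x),\qquad R^j_\xi:=\bigotimes_{n\in N_j}\B(H_n(x)),\qquad\cN^j_\xi:=\B\Big(\bigoplus_{\eta\in[\xi]_j}H^j_\eta\Big)\otimes R^j_\xi.$$
The factors $R^j_\xi$ and $\cN_\xi^j$ depend only on $[\xi]_j$. Let $p_\eta\in\cN^j_\xi$ be the projection onto the summand $H^j_\eta$, so that $p_\eta\cN^j_\xi p_\eta=Q_\eta$.

With $H:=\bigotimes_{n\in N_j\setminus N_{j+1}}H_n(x)$, we have $R^j_\xi=\B(H)\otimes R^{j+1}_\xi$ and $H^{j+1}_\eta=H^j_\eta\otimes H$ for all $\eta\in[\xi]_j$. This identifies $\cN^j_\xi$ with the corner of $\cN_\xi^{j+1}$ cut out by $\sum_{\eta\in[\xi]_j}p_\eta$. Let $\cN_\xi$ be the semifinite factor generated by $\bigcup_j\cN^j_\xi$, with the trace $\Tr_\xi$ normalized by $\Tr_\xi(p_\xi)=1$. By \eqref{eq:RN},
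$$\Tr_\xi(p_\eta)=\dim H^j_\eta/\dim H^j_\xi=\omega(\eta,\xi)^{1/2}.$$
By \eqref{eq:cond}, we have $\sum_{\eta\in[\xi]_j}\omega(\eta,\xi)\geq2^{j-1}$, so $\Tr_\xi(1)=\infty$. As an infinite amplification of $Q_\xi$, the factor $\cN_\xi$ is isomorphic to $\cN$. For $(\eta,\xi)\in\cR$, we have $\cN_\eta=\cN_\xi$ and $\Tr_\eta=\omega(\eta,\xi)^{-1/2}\Tr_\xi$.

The matrix units in the construction make $(\cN_\xi)_\xi$ a measurable field. Choose measurable isomorphisms $\pi_\xi\colon\cN_\xi\to\cN$, and put
$$\beta(\eta,\xi):=\pi_\eta\circ\pi_\xi^{-1}\quad\text{and}\quad p(\xi):=\pi_\xi(p_\xi).$$
Then $\beta$ is a cocycle, $\md\beta$ is cohomologous to $\omega^{-1/2}$, and $p\cQ p\simeq Q$. The fiber of $p\cK_\beta p$ at $(\eta,\xi)\in\cR_j$ is the $Q_\eta$-$Q_\xi$-bimodule
\begin{equation}\label{eq:fiber}
p_\eta L^2(\cN_\xi)p_\xi=H^j_\eta\otimes\overline{H^j_\xi}\otimes L^2(R^j_\xi).
\end{equation}

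On the other hand, over the point $[\xi]_j$ of the spectrum of $\cZ(Q_j)$, the inclusion $Q_j\subset Q$ is
$$R^j_\xi\subset\bigoplus_{\eta\in[\xi]_j}\B(H^j_\eta)\otimes R^j_\xi.$$
Hence $L^2(Q)\otimes_{Q_j}L^2(Q)$ is a direct integral over $\cR_j$. Its fiber at $(\eta,\xi)$ is $L^2(\B(H_\eta^j))\otimes L^2(\B(H^j_\xi))\otimes L^2(R^j_\xi)$, which is a nonzero finite multiple of \eqref{eq:fiber}. Since $\cR=\bigcup_j\cR_j$, we conclude that $\cK\simeq(p\cK_\beta p)^\infty$.
\end{proof}

\subsection*{Proof of Theorem \ref{thmD}}

\begin{proof}[Proof of Theorem \ref{thmD}]
We have seen that $\Gamma_\cU$ is locally virtually free, and it is ICC by Proposition \ref{pro:core}. Its factor has fundamental group $\R_+^*$ by \eqref{eq:model} and Lemma \ref{lem:trace}(1). We use a tilde for the objects associated with $\cU'$.

Suppose that $M\simeq\widetilde M$, and identify the two factors. The subalgebras $Q$ and $\widetilde Q$ are amenable and quasi-regular, and each commutes with a copy of $L\F_\infty$. By \eqref{eq:model} and Theorem \ref{thm:KV}, we have $Q\preceq_M\widetilde Q$ and $\widetilde Q\preceq_MQ$. Theorem \ref{thmC} and Proposition \ref{pro:core} show that $W_\cU$ and $W_{\cU'}$ are conjugate.

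Conversely, suppose that the flows are conjugate. The relations $\cR$ and $\widetilde\cR$ are ergodic, hyperfinite and of type III. By Theorem \ref{thm:Krieger}, we may assume that $\Xi=\widetilde\Xi$, that $\cR=\widetilde\cR$, and that $m$ and $\widetilde m$ are equivalent. Then $\omega$ and $\widetilde\omega$ are cohomologous. Take $(\beta,p)$ and $(\widetilde\beta,\widetilde p)$ from Lemma \ref{lem:normal}. The modules of $\beta$ and $\widetilde\beta$ are cohomologous.

For any measurable $\theta\colon\Xi\to\Aut(\cN)$, the conclusion of Lemma \ref{lem:normal} remains valid if we replace $\beta(\eta,\xi)$ by $\theta(\eta)\beta(\eta,\xi)\theta(\xi)^{-1}$ and $p(\xi)$ by $\theta(\xi)(p(\xi))$. Taking $\theta$ with values in a trace scaling flow, we first arrange that $\md\beta=\md\widetilde\beta$. By Theorem \ref{thm:cohomology}, we can then arrange that $\widetilde\beta(\eta,\xi)=\Ad(u(\eta,\xi))\circ\beta(\eta,\xi)$. Right multiplication by $u(\eta,\xi)^*$ is now an isomorphism of $\cQ$-bimodules $\cK_\beta\simeq\cK_{\widetilde\beta}$.

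Since $p$ and $\widetilde p$ have central support $1$, there are projections $q\leq p$ and $\widetilde q\leq\widetilde p$ with central support $1$ which are equivalent in $\cQ$. Regard them as projections of $Q$ and $\widetilde Q$. We obtain an isomorphism of pairs
$$(qQq,\,q\cK q)\simeq(\widetilde q\widetilde Q\widetilde q,\,\widetilde q\widetilde\cK\widetilde q),$$
which need not preserve the traces. By (C3), the circular extensions of these two pairs are the factors $qMq$ and $\widetilde q\widetilde M\widetilde q$. They are isomorphic by Lemma \ref{lem:trace}(2). Finally, Lemma \ref{lem:trace}(1) gives $M\simeq qMq\simeq\widetilde q\widetilde M\widetilde q\simeq\widetilde M$.
\end{proof}

\section{Coding ergodic transformations}

In this section we prove Theorem \ref{thmA}. Put $Y:=[0,1]$ and fix $T\in\Erg$. The \textit{suspension} of $T$ will mean the translation action of $\R$ on the algebra of all $F\in L^\infty(Y\times\R)$ with $F(Ty,s-\log4)=F(y,s)$. This is the flow built over $T$ under the constant roof $\log4$.

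\subsection*{A cocycle on the tail relation}

Let $\Sigma:=Y\times\{0,1\}^\N$, with the product of Lebesgue measure and the fair coin measure. Define
$$\Theta(y,\varepsilon):=(T^{-\varepsilon_1}y,(\varepsilon_2,\varepsilon_3,\dots)).$$
For each $l$, the map $(\varepsilon_1,\dots,\varepsilon_l,\Theta^l)$ is a measure preserving isomorphism from $\Sigma$ onto $\{0,1\}^l\times\Sigma$. Let $\mathcal S_l$ be the equivalence relation whose classes are the fibers of $\Theta^l$, and put $\mathcal S:=\bigcup_l\mathcal S_l$. The $\mathcal S$-class of $(y,\varepsilon)$ consists of the points $(T^by,\varepsilon')$, where $\varepsilon'$ is tail equivalent to $\varepsilon$ and
$$b=b(\varepsilon',\varepsilon):=\sum_i(\varepsilon_i'-\varepsilon_i).$$
Finite permutations of $\varepsilon$ have $b=0$, and by the Hewitt--Savage law a function invariant under them does not depend on $\varepsilon$. This has two consequences. First, $\mathcal S$ is ergodic. Second, the translation action on the algebra of all $F\in L^\infty(\Sigma\times\R)$ such that
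\begin{equation}\label{eq:susp}
F(T^by,\varepsilon',s-b\log4)=F(y,\varepsilon,s)
\end{equation}
for all tail equivalent $\varepsilon,\varepsilon'$ is the suspension of $T$.

The next lemma is a case of Vershik's lacunary isomorphism theorem \cite{Ve68}. We include a proof because we need the dependence on $T$ to be Borel.

\begin{Lem}\label{lem:lacunary}
There are integers $0=L_0<L_1<\cdots$ and a measure preserving isomorphism $\Phi\colon\Sigma\to X$ which carries each $\mathcal S_{L_k}$ onto the relation ``$x_i=x_i'$ for all $i>L_k$''.
\end{Lem}
\begin{proof}
Fix a measure preserving Borel bijection $u\colon\Sigma\to[0,1]$, independent of $T$. For $\sigma\in\Sigma$, let $r_l(\sigma)\in\{0,\dots,2^l-1\}$ be the number of points $\sigma'$ in the $\mathcal S_l$-class of $\sigma$ with $u(\sigma')<u(\sigma)$. Then $(r_l,\Theta^l)$ is a measure preserving isomorphism from $\Sigma$ onto $\{0,\dots,2^l-1\}\times\Sigma$.

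For rational $t\in[0,1]$, the proportion of points with $u<t$ in the $\mathcal S_l$-class of $\sigma$ is a reverse martingale. Since $\mathcal S$ is ergodic, it converges to $t$ almost everywhere. By monotonicity in $t$, we get $2^{-l}r_l\to u$ almost everywhere.

We choose $l_1,l_2,\dots$ inductively, and put $L_k:=l_1+\dots+l_k$ and $\rho_k:=r_{l_k}\circ\Theta^{L_{k-1}}$. Suppose that $l_1,\dots,l_{k-1}$ are chosen. The functions $\rho_1,\dots,\rho_{k-1}$ and $u\circ\Theta^{L_{k-1}}$ generate the $\sigma$-algebra of $\Sigma$. So $u$ is an $L^2$-limit of continuous functions of them. As $2^{-l}r_l\to u$, there is $l\geq1$ such that $u$ is at $L^2$-distance less than $1/k$ from a function of $\rho_1,\dots,\rho_{k-1},r_l\circ\Theta^{L_{k-1}}$. Let $l_k$ be the least such $l$.

Let the coordinates $x_i$ of $\Phi$, for $L_{k-1}<i\leq L_k$, be the binary digits of $\rho_k$. They are independent and uniform, and $u$ is measurable with respect to them. So $\Phi$ is a measure preserving isomorphism. On an $\mathcal S_{L_k}$-class, the coordinates $x_i$ with $i>L_k$ are constant, while $(x_1,\dots,x_{L_k})$ takes each of its $2^{L_k}$ values once. This proves the lemma.
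\end{proof}

\begin{Pro}\label{pro:coding}
There is an admissible sequence $\cU(T)$, depending on $T$ in a Borel way, such that $W_{\cU(T)}$ is conjugate to the suspension of $T$.
\end{Pro}
\begin{proof}
Identify $\Sigma$ with $X$ by Lemma \ref{lem:lacunary}, so that $\mathcal S$ becomes the tail relation. The function $\phi_k:=\sum_{L_{k-1}<i\leq L_k}\varepsilon_i$ is $\mathcal S_{L_{k-1}}$-invariant. So it depends only on the coordinates $x_i$ with $i>L_{k-1}$, and
$$b(x',x)=\sum_k\big(\phi_k(x')-\phi_k(x)\big).$$
There are a finite set $I_k\subset\{i\mid i>L_{k-1}\}$ with $|I_k|\geq k+1$ and a function $\psi_k\colon\bits^{I_k}\to\{0,1,2,\dots\}$ such that
$$\mu\big(\{x\mid\phi_k(x)\neq\psi_k(x|_{I_k})\}\big)<2^{-k}.$$
We take the first such pair $(I_k,\psi_k)$ in a fixed enumeration.

For a nonzero $v\in\bits^{I_k}$, let $v^\perp\subset Z$ be the subgroup of those $z$ which are supported on $I_k$ and satisfy $\sum_iz_iv_i=0$. It is nonzero because $|I_k|\geq2$. A point $x\in X$ vanishes on $v^\perp$ exactly when $x|_{I_k}\in\{0,v\}$. Let the $k$-th \textit{block} consist of $\psi_k(v)$ copies of $v^\perp$ for each nonzero $v\in\bits^{I_k}$, listed in a fixed order. Let $\cU(T)$ be the concatenation of the blocks.

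Write $A_k$ for the sum of the functions $a_n$ over the $k$-th block. If $x|_{I_k}\neq0$, then $A_k(x)=\psi_k(x|_{I_k})$. Hence
$$\mu(A_k\neq\phi_k)<2^{-k}+2^{-k-1}.$$
Since $\mu(\phi_k\neq0)\geq1/2$, the blocks with $k\geq2$ are nonempty. As $L_k\to\infty$, the sequence $\cU(T)$ is admissible. By the Borel--Cantelli lemma, $\chi:=\sum_k(A_k-\phi_k)$ is almost everywhere a finite sum, and
$$c(x',x)=b(x',x)+\chi(x')-\chi(x).$$
The change of variables $(x,s)\mapsto(x,s-\chi(x)\log4)$ commutes with translations and turns \eqref{eq:W} into \eqref{eq:susp}. So $W_{\cU(T)}$ is conjugate to the suspension of $T$.

It remains to check that the construction is Borel. Choose Borel maps $(T,y)\mapsto T^{\pm1}y$ on $\Erg\times Y$ which represent each $T^{\pm1}$ almost everywhere. Then $\Theta$ and the $r_l$ are jointly Borel in $T$ and the point of $\Sigma$, so integrals of bounded functions built from them are Borel in $T$. The only choices made were $l_k$ and $(I_k,\psi_k)$. Each is the first member of a countable list to satisfy a strict inequality involving finitely many such integrals. By induction on $k$, they are Borel functions of $T$, and so is $\cU(T)$.
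\end{proof}

\subsection*{Proof of Theorem \ref{thmA}}

\begin{proof}[Proof of Theorem \ref{thmA}]
Put $\Gamma_T:=\Gamma_{\cU(T)}$. It is ICC and locally virtually free by Theorem \ref{thmD}. By Britton's lemma, whether a given word in the generators of $\Gamma_\cU$ is trivial depends on only finitely many $U_n$. Enumerating the words and discarding those which repeat an earlier element, we get a group structure on $\N$ which is a Borel function of $\cU$. So $T\mapsto\Gamma_T$ is Borel.

Conditions (2) and (3) are equivalent, because the fundamental groups are $\R_+^*$. A suspension preserves a probability measure, so it is not conjugate to the translation action on $L^\infty(\R)$. By Theorem \ref{thmD} and Proposition \ref{pro:coding}, condition (2) holds if and only if the suspensions of $T$ and $T'$ are conjugate. In particular, (1) implies (2).

Conversely, take a conjugacy between the two suspensions, and realize both on $Y\times[0,\log4)$. Since the flows are ergodic, the conjugacy preserves the invariant probability measures. It also sends the eigenfunction $e^{2\pi is/\log4}$ to a scalar multiple of itself. After composing with the flow at a suitable time, we may assume that it preserves this eigenfunction, and hence the coordinate $s$. For almost every $s$, it then restricts to a measure preserving isomorphism of $Y\times\{s\}$ which intertwines the two flows at time $\log4$. On $Y\times\{s\}$ these maps are $T$ and $T'$. So $T$ and $T'$ are conjugate.
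\end{proof}

\end{document}
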